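\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\sh}{sinh}
\DeclareMathOperator{\ch}{cosh}
\DeclareMathOperator{\tr}{trace}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}\newcommand{\sT}{\mathsf T}
\newcommand{\ob}{\mathsf b}\newcommand{\oc}{\mathsf c}
\newcommand{\up}{\mathord{\uparrow}}\newcommand{\dn}{\mathord{\downarrow}}
\newcommand{\la}{\lambda}\newcommand{\vp}{\varphi}\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Toeplitz plus Hankel determinants and the corner free energy of the self-dual Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

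\begin{abstract}
We determine the constant term in the asymptotics of the partition function of the self-dual $Q$-state Potts model on a large rectangle with free boundary, for all $Q>4$ and all anisotropies. It is the infinite product conjectured by Vernier and Jacobsen. The Bethe ansatz reduces the problem to a determinant of Toeplitz plus Hankel type whose symbol varies with the size. We evaluate it by splitting off two scalar factors, one for each of two reflection symmetries.
\end{abstract}

\section{Introduction}

The subject of this paper is the contribution of the four corners to the free energy of the two-dimensional Potts model. Consider the square grid with $M$ rows and $N$ columns of vertices, and its partition function
\[
Z_{M,N}=\sum_{A}v_1^{\,h(A)}v_2^{\,v(A)}Q^{\,k(A)} .
\]
Here $A$ runs over all sets of edges, $h(A)$ and $v(A)$ count its horizontal and vertical edges, and $k(A)$ is the number of components, including isolated vertices. For integer $Q$ this is the Potts model with free boundary and couplings $\log(1+v_1)$, $\log(1+v_2)$. We assume that $Q>4$ and that the model is self-dual, $v_1v_2=Q$. Write
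\[
\sqrt Q=2\ch\la,\quad x=e^{-\la},\quad q=x^2,\quad
y=\frac{v_1}{\sqrt Q}=\frac{\sh\theta}{\sh(\la-\theta)},\quad 0<\theta<\la .
\]
One expects $-\log Z_{M,N}$ to behave like $MNf_b+Mf_s+Nf_s'+f_c$. From series expansions in the isotropic case, Vernier and Jacobsen \cite{VJ} conjectured that
\begin{equation}\label{fc}
e^{-f_c}=\prod_{k=1}^\infty\frac1{(1-q^{4k-3})(1-q^{4k-2})^4(1-q^{4k-1})} .
\end{equation}

The bulk term $f_b$ goes back to Baxter \cite{B73}. The surface terms were calculated by Owczarek and Baxter \cite{OB} for $Q<4$ and by Baxter \cite{B16} for $Q>4$. In \cite{B16} it is also argued, under analyticity assumptions, that $f_c$ does not depend on $\theta$, but its value is not derived. The corresponding conjecture for the square lattice Ising model was settled with free fermions \cite{B17,Hu}. For $Q>4$, rigorous work such as \cite{DGHMT,FK} concerns quantities in the bulk. We know of no earlier derivation of (\ref{fc}), rigorous or not.

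Our purpose is to prove (\ref{fc}) for all $Q>4$ and all $\theta$. More precisely, we show in Theorem \ref{main} that, for some $c>0$,
\begin{equation}\label{exp}
\log Z_{M,N}=-MNf_b-Mf_s(\theta)-Nf_s(\la-\theta)-f_c+O(Me^{-cN}+Ne^{-cM}),
\end{equation}
where $f_c$ is given by (\ref{fc}) and
\begin{align}
-f_b&=\log\frac{\sqrt Q}{y}+2\theta+4\sum_{n=1}^\infty\frac{q^n\sh 2n\theta}{n(1+q^n)},\label{fb}\\
f_s(\theta)&=2\sum_{n=1}^\infty\frac{q^n(1-q^n)\sh 2n\theta}{n(1+q^{2n})}.\label{fs}
\end{align}
The conjectures of \cite{VJ} for other lattices are not addressed here.

The method comes from the work of Basor and Ehrhardt \cite{BE} on monomers in the triangular dimer model. They evaluate a Szeg\H o--Widom constant by removing a scalar factor from the symbol, at the price of an explicit exponential of traces. What remains is banded, and they treat it by the identity for complementary minors which underlies the Borodin--Okounkov formula. The Potts model is not a free fermion model, but $f_c$ is governed by the overlap of a product state with a Bethe vector, and this overlap is the square of a determinant. The determinant involves two reflections, $z\mapsto1/z$ and $z\mapsto q/z$. We split its symbol into two scalar factors, each invariant under one of them. Once both are removed, a banded triangular operator is left. All these steps are exact, which matters because the logarithm of the symbol is of order $N$.

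Sections \ref{s2} and \ref{s3} contain this operator theory and do not refer to the Potts model. In Section \ref{s4} we locate the Bethe roots, and in Section \ref{s5} we compute the constant for $M\to\infty$ followed by $N\to\infty$. Section \ref{s6} removes the restriction on the order of the limits. The reduction to a determinant is carried out in the Appendix.

\section{Determinant identities}\label{s2}

Let $H^2$ be the Hardy space of the unit circle, and let $[\,\cdot\,]_+$ be the projection onto it. For $f=\sum f_nz^n$ analytic near the circle, put $\tilde f(z)=f(1/z)$, and let $T(f)=(f_{j-k})$ and $H(f)=(f_{j+k+1})$, $j,k\ge0$, be the Toeplitz and Hankel operators on $H^2$. From $T(fg)=T(f)T(g)+H(f)H(\tilde g)$ one obtains
\[
c(f,g):=\tr\,[T(f),T(g)]=\sum_{n\ge1}n(f_{-n}g_n-f_ng_{-n}).
\]

\begin{proposition}\label{p21}
Let $X_i=T(f_i)+C_i$, where the $C_i$ are trace class and $f_1+\dots+f_m=0$. Then $e^{X_1}\cdots e^{X_m}-I$ is trace class, and
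\[
\det(e^{X_1}\cdots e^{X_m})=\exp\Big(\sum_i\tr C_i+\frac12\sum_{i<j}c(f_i,f_j)\Big).
\]
\end{proposition}
\begin{proof}
If $[X,X']$ is trace class, then $\det(e^Xe^{X'}e^{-X-X'})=\exp(\frac12\tr[X,X'])$ by \cite{E}. Iterate this, and note that $\sum X_i=\sum C_i$ and $\tr[X_i,X_j]=c(f_i,f_j)$.
\end{proof}

Let $\Pi_N$ be the projection onto the polynomials of degree less than $N$. If $A$ is invertible and $A-I$ is trace class, then \cite[Sect.~2]{BE}
\begin{equation}\label{jac}
\det\Pi_NA\Pi_N=\det A\cdot\det\Pi_N^\perp A^{-1}\Pi_N^\perp .
\end{equation}

We now introduce the two reflections. For $b\in H^2$ put
\[
b^\flat(z)=b(z)+b(q/z)-b(0),\qquad b^\sharp(z)=zb(z)-z^{-1}b(1/z).
\]
The first map identifies $H^2$ with the functions on $q<|z|<1$ that have $L^2$ boundary values and are invariant under $z\mapsto q/z$. The second identifies $H^2$ with the functions in $L^2$ that change sign under $z\mapsto 1/z$.

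For $f$ analytic on $q\le|z|\le1$ with $f(q/z)=f(z)$, define $\cM(f)$ by $(\cM(f)b)^\flat=fb^\flat$. For $f=\tilde f$, define $\cN(f)$ by $(\cN(f)b)^\sharp=fb^\sharp$. Both $\cM$ and $\cN$ are multiplicative. Their matrices are
\[
\cM(f)=(f_{j-k}+\mathbf 1_{k\ge1}\,q^kf_{j+k}),\qquad \cN(f)=(f_{j-k}-f_{j+k+2}).
\]
They differ from $T(f)$ by trace class operators, with traces
\begin{equation}\label{traces}
\sum_{m\ge1}q^mf_{2m}\qquad\text{and}\qquad-\sum_{m\ge1}f_{2m},
\end{equation}
respectively. Operators of the second kind were studied in \cite{BE0}. The two pictures are linked by the operator $\cU$ given by
\[
(\cU b)^\sharp=zb^\flat(z)-z^{-1}b^\flat(1/z),\qquad\text{that is,}\qquad(\cU b)_j=b_j-q^{j+2}b_{j+2}.
\]
Clearly $\|\cU-I\|<1$, $\cU-I$ is trace class, and $\det\cU=1$.

If $F$ is analytic and nonzero near $0$ with $F(0)=1$, we write $\log F(w)=\sum_{n\ge1}\hat F_nw^n$. Let $a$ and $\psi$ be two such functions with real coefficients, analytic and nonzero on the closed unit disk. Define $\kappa$ and $\nu$ by
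\begin{equation}\label{kn}
\hat\kappa_n=\frac{2\hat\psi_n-\hat a_n}{1-q^n},\qquad\hat\nu_n=\hat\kappa_n-\hat\psi_n ,
\end{equation}
and put $\kappa^*(z)=\kappa(q/z)$. Comparing the coefficients of the logarithms gives the splitting on which everything rests,
\begin{equation}\label{split}
\chi:=\frac{\tilde\psi}{\psi\,\tilde a}=\nu\tilde\nu\cdot\frac1{\kappa\kappa^*}.
\end{equation}

\begin{theorem}\label{t22}
Let $\cS=\cN(\nu\tilde\nu)\,\cU\,\cM(1/\kappa\kappa^*)$ and $A=T(a)\cS^*\cS\,T(\tilde a)$. Then $A$ is invertible, $A-I$ is trace class, and $\det A=e^{\cE}$, where
\[
\cE=\sum_{n\ge1}n\big(\hat a_n\hat\psi_n-(1-q^n)\hat\kappa_n\hat\nu_n\big)-2\sum_{m\ge1}\big(\hat\nu_{2m}+q^m\hat\kappa_{2m}\big).
\]
\end{theorem}
\begin{proof}
With $f_1=\log\nu\tilde\nu$ and $f_2=-\log\kappa\kappa^*$ we have $\cS=e^{\cN(f_1)}\cU e^{\cM(f_2)}$. The factors $\cU$ and $\cU^*$ can be moved to one end of $A$ by conjugation, and then they contribute the determinant $1$. What is left is a product of six exponentials, with symbols
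\[
\log a,\quad\tilde f_2,\quad\tilde f_1,\quad f_1,\quad f_2,\quad\log\tilde a .
\]
These sum to zero by (\ref{split}), so Proposition \ref{p21} applies. By (\ref{traces}) the trace class parts give the second sum in $\cE$. The commutators add up to
\[
2c(f_1,f_2)+c(\log a,\log\tilde\chi)+c(\log a\tilde\chi,\log\chi).
\]
Here $c(f_1,f_2)=-\sum n(1-q^n)\hat\kappa_n\hat\nu_n$, and each of the other two terms equals $\sum n\hat a_n\hat\psi_n$.
\end{proof}

\section{A Szeg\H o type theorem for varying symbols}\label{s3}

Let $q<r<1$, and let $a$ and $\psi$ be as above, but analytic and nonzero for $|w|\le1/r$. Put
\[
\Theta=z^{N+1}\tilde\psi/\psi,\qquad Y=\Theta^2,\qquad\omega=zY'/Y .
\]
We make three assumptions:
\begin{equation}\label{hyp}
|\Theta|\le\eps\le\tfrac12\ \text{ on }|z|=r,\qquad\omega>0\ \text{ on }|z|=1,\qquad\sum_n|\hat\nu_n|r^{-n}\le C_0 .
\end{equation}
Since $\tilde Y=1/Y$, the argument principle shows that $1-Y$ has $2N+2$ zeros in the annulus $r\le|z|\le1/r$. As $\arg Y$ is increasing, they are simple and lie on the unit circle. They are $\pm1$ and $z_j^{\pm1}$, with $z_1,\dots,z_N$ in the upper half plane. For $h=\tilde h$ analytic on the annulus, the residue theorem gives
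\begin{equation}\label{quad}
\sum_{Y(z)=1}\frac{h(z)}{\omega(z)}=h_0+\frac1{\pi i}\oint_{|z|=r}\frac{hY}{1-Y}\,\frac{dz}z .
\end{equation}
The determinant we need is
\begin{equation}\label{D}
D=\det\big(F_m(z_j)-F_m(1/z_j)\big)_{1\le j\le N,\ 0\le m<N},\qquad F_m=z^{-N}a(z)\,(z^m)^\flat .
\end{equation}

\begin{theorem}\label{t31}
Assume (\ref{hyp}) and that $N\eps$ is sufficiently small. Then
\[
|D|^2=e^{\cE}\prod_{j=1}^N|a(z_j)|^4\omega(z_j)\cdot\big(1+O(N\eps)\big).
\]
All constants depend only on $q$, $r$ and $C_0$.
\end{theorem}
\begin{proof}
For $b\in H^2$ put $\gamma_b=z\nu\tilde\nu b^\flat$ and $g=\cN(\nu\tilde\nu)\cU b$, so that $g^\sharp=\gamma_b-\tilde\gamma_b$. By the third assumption, $\|b\|$ and $\|g\|$ are comparable, and the $L^2$ norms of $\gamma_b$ on $|z|=1$ and on $|z|=r$ are $O(\|g\|)$.

We first show that
\begin{equation}\label{gram}
\det\Pi_N\cS^*\cS\,\Pi_N=e^\cE(1+O(\eps)).
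\end{equation}
The operator $T(\tilde a)$ is upper triangular with unit diagonal, so the left side equals $\det\Pi_NA\Pi_N$. In view of (\ref{jac}) and Theorem \ref{t22}, we have to estimate $\det\Pi_N^\perp A^{-1}\Pi_N^\perp$. By (\ref{split}),
\[
(\cS T(\tilde a))^{-1}g=[\kappa\kappa^*b^\flat/\tilde a]_+=[z^N\gamma_b/\Theta]_+ .
\]
Hence $\Pi_N^\perp A^{-1}\Pi_N^\perp$ is unitarily equivalent to $RR^*$, where $Rg=[\gamma_b/\Theta]_+$.

Now $\gamma_b=zg+\rho$ with $\rho=\tilde\gamma_b-\tilde g/z$. The function $\rho$ continues to $1<|z|\le1/r$, and its norm on $|z|=1/r$ is $O(\|g\|)$. On that circle $|1/\Theta|\le\eps$. So the $j$th coefficient of $\rho/\Theta$ is $O(\eps r^j\|g\|)$, and $R-T(z/\Theta)$ has trace norm $O(\eps)$. For the same reason $H(z/\Theta)$ has trace norm $O(\eps)$. Since $|\Theta|=1$ on the unit circle,
\[
T(z/\Theta)T(z/\Theta)^*=I-H(z/\Theta)H(z/\Theta)^*.
\]
Thus $\det RR^*=1+O(\eps)$, which proves (\ref{gram}).

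Next let $p$ be a real polynomial of degree less than $N$, and take $b=\cM(1/\kappa\kappa^*)p$. Then $g=\cS p$ and
\[
\gamma_b=z\chi p^\flat=\Theta\tilde\eta,\qquad\eta(z):=z^Np^\flat(1/z)/a(z).
\]
The function $\eta$ is analytic in the disk and vanishes at $0$. Its norm on $|z|=r$ is therefore at most its norm on $|z|=1$, which is $O(\|\cS p\|)$. The function $G_p=(\cS p)^\sharp$ is analytic on the annulus and imaginary on the unit circle, and
\[
\Theta G_p=\Theta\gamma_b-\eta=-\eta+O(\eps\|\cS p\|)\quad\text{in }L^2(|z|=r).
\]
Apply (\ref{quad}) to $h=-G_pG_{p'}$, where $p'$ is a second such polynomial and $\eta'$ corresponds to it. The integral of $\eta\eta'\,dz/z$ vanishes, and $G_p(\pm1)=0$. Consequently
\[
\sum_{j=1}^N\frac{G_p(z_j)\overline{G_{p'}(z_j)}}{\omega(z_j)}=\langle\cS p,\cS p'\rangle+O\big(\eps\|\cS p\|\,\|\cS p'\|\big).
\]
The determinants of these two forms have ratio $1+O(N\eps)$. Finally $\Theta(z_j)=\pm1$, so for $p=z^m$
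\[
F_m(z_j)-F_m(1/z_j)=|a(z_j)|^2(\tilde\eta-\eta)(z_j)=\pm|a(z_j)|^2G_p(z_j),
\]
with a sign that depends only on $j$. The theorem now follows from (\ref{gram}).
\end{proof}

\section{The basic computations}\label{s4}

Let $s=x^{1/2}\up\dn-x^{-1/2}\dn\up\in\mathbb C^2\otimes\mathbb C^2$, and let $e_k$ be the operator $|s\rangle\langle s|$ acting on the factors $k,k+1$ of a tensor power of $\mathbb C^2$. On $(\mathbb C^2)^{\otimes2N}$ put
\[
B=s^{\otimes N},\qquad\sT=\prod_{k=1}^{N-1}(1+ye_{2k})\prod_{k=1}^N(1+ye_{2k-1}).
\]
We restrict $\sT$ to the vectors with $N$ down spins. As recalled in the Appendix,
\begin{equation}\label{ZT}
Z_{M,N}=\Big(\frac{\sqrt Q}y\Big)^{MN}\Big(\frac y{1+y\sqrt Q}\Big)^N\langle B|\sT^M|B\rangle .
\end{equation}

From now on let $\beta_\pm=xe^{\pm\theta}$ and
\[
a(w)=(1-\beta_+w)^N(1-\beta_-w)^N .
\]
Given $z_j=e^{ik_j}$ with $0<k_1<\dots<k_N<\pi$, define
\begin{equation}\label{phi}
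P(w)=\prod_{j=1}^N(1-z_jw)(1-w/z_j),\qquad\vp(w)=\frac{a(w)^2(1-qw^2)}{P(qw)},
\end{equation}
and $Y=z^{2N+2}\tilde\vp/\vp$. This agrees with Section \ref{s3} if $\psi=\vp^{1/2}$. With $\omega_j=z_jY'(z_j)/Y(z_j)$, let
\[
\cG=\Big(\omega_j\delta_{jl}+4\sum_{n\ge1}q^n\sin nk_j\sin nk_l\Big)_{j,l=1}^N,
\]
\[
V=\prod_j|z_j-z_j^{-1}|\prod_{j<l}|z_j+z_j^{-1}-z_l-z_l^{-1}| .
\]
The following identity is proved in the Appendix.

\begin{proposition}\label{basic}
Suppose that $Y(z_j)=1$ for all $j$ and that $\det\cG\ne0$. Then $\sT$ has a right eigenvector $\Omega$ and a left eigenvector $\Omega'$ with eigenvalue
\begin{equation}\label{tau}
\tau_N=e^{2N\theta}P(\beta_-)/P(\beta_+).
\end{equation}
They satisfy $\langle\Omega'|\Omega\rangle\ne0$, and with $D$ as in (\ref{D}),
\begin{equation}\label{w}
w_N:=\frac{\langle B|\Omega\rangle\langle\Omega'|B\rangle}{\langle\Omega'|\Omega\rangle}
=\Big(\frac{(1-\beta_+^2)(1-\beta_-^2)}x\Big)^N\frac{|D|^4}{V^2\det\cG}\prod_{j=1}^N\frac{|\vp(z_j)|}{|a(z_j)|^6}.
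\end{equation}
\end{proposition}

We solve the equations $Y(z_j)=1$ by a fixed point argument, in the spirit of the nonlinear integral equations of \cite{KBP}. Let $d_n$ be the Taylor coefficients of $\log(1-w^2)$, so that $d_n=-2/n$ for even $n$ and $d_n=0$ for odd $n$. Define $\vp^\infty$ and $P^\infty$ by
\begin{equation}\label{lim}
\hat\vp^\infty_n=\frac{2\hat a_n+(x^n+q^n)d_n}{1+q^n},\qquad\hat P_n^\infty=\hat\vp_n^\infty-d_n .
\end{equation}
These two functions are related by the second equation in (\ref{phi}).

For the next two lemmas we keep $y$ fixed and let $x$ vary in $(0,x_0]$, where $x_0<1$ is the value of interest. Since $e^{2\theta}=(1+y/x)/(1+xy)$, the numbers $\beta_\pm$ are continuous on $[0,x_0]$, are less than $1$, and vanish at $x=0$.

\begin{lemma}\label{roots}
There are $c>0$, $N_0$ and radii $\max\beta_+<r'<r<1$ with the following property. For $N\ge N_0$ and $0<x\le x_0$ the equations $Y(z_j)=1$ have a solution, continuous in $x$, such that with $\eps=e^{-cN}$
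\begin{itemize}
\item[(a)] $Y=O(\eps^2)$ on $|z|=r$ and $\omega>0$ on $|z|=1$;
\item[(b)] $P=P^\infty e^{\delta}$ on $|w|\le r'$, where $\delta=O(\eps^2)$, and $\vp(w)=\vp^\infty(w)e^{-\delta(qw)}$;
\item[(c)] $(1-z^2)P/(\vp\,(1-Y))=1+O(\eps^2)$ on $|z|=1$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider
\[
\vartheta(z)=z\exp\sum_{n\ge1}\frac{\beta_+^n+\beta_-^n}{n(1+q^n)}(z^n-z^{-n}),\qquad
\frac d{dk}\arg\vartheta(e^{ik})=\sum_{n\in\mathbb Z}\frac{\ch n\theta}{\ch n\la}e^{ink}.
\]
The last sum is positive by Poisson summation, because
\[
\int_{\mathbb R}\frac{\ch\theta t}{\ch\la t}e^{ikt}\,dt=\frac{2\pi}\la\,\frac{\cos(\pi\theta/2\la)\ch(\pi k/2\la)}{\ch(\pi k/\la)+\cos(\pi\theta/\la)}>0 .
\]
At $x=0$ we have $\vartheta=z$. By compactness there are $r\in(\max\beta_+,1)$ and $c>0$ with $|\vartheta|\le e^{-c}$ on $|z|=r$ for all $x\in[0,x_0]$. Choose $r'\in(\max\beta_+,r)$, and note that $q/r<x\le\beta_+<r'$.

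Let $\delta$ belong to the disk algebra of $|w|\le r'$, with real coefficients, $\delta(0)=0$ and $\|\delta\|_\infty\le1$. Define $\vp(w)=\vp^\infty(w)e^{-\delta(qw)}$ and $Y=z^{2N+2}\tilde\vp/\vp$. Then $Y/\vartheta^{2N}$ and its inverse are uniformly bounded on $r\le|z|\le1/r$. Hence (a) holds for large $N$. As in Section \ref{s3}, the zeros of $1-Y$ in the annulus are $\pm1$ and $N$ pairs $z_j^{\pm1}$. Let $P$ be the polynomial formed from these $z_j$.

The quotient in (c) is analytic and nonzero on the annulus, is invariant under $z\mapsto1/z$, and has winding number zero. So it equals $e^\Lambda$ with $\Lambda=\tilde\Lambda$. On $|z|=r$ write $\log(1-Y)=\sum_{n\in\mathbb Z}\ell_nz^n$, so that $\ell_n=O(\eps^2r^{-n})$. The function $\log((1-z^2)P/\vp)$ is analytic for $|z|\le r$ and vanishes at $0$. It follows that $\Lambda_n=\Lambda_{-n}=-\ell_{-n}$ for $n\ge0$. This gives (c), and also
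\[
\log\frac{(1-w^2)P(w)}{\vp(w)}=\sum_{n\ge1}(\ell_n-\ell_{-n})w^n=:E[\delta](w).
\]
Therefore $P=P^\infty e^\delta$ if and only if
\[
\delta(w)+\delta(qw)=E[\delta](w).
\]
The map $\delta\mapsto\delta(q\,\cdot)$ has norm at most $q$ by the Schwarz lemma. The norm and the Lipschitz constant of $E$ are $O(\eps^2)$. For large $N$, uniformly in $x$, the contraction principle yields a unique solution. It is $O(\eps^2)$ and is continuous in $x$. For this $\delta$, the functions $\vp$ and $P$ satisfy (\ref{phi}).
\end{proof}

By (a) the matrix $\cG$ is positive definite, so Proposition \ref{basic} applies to this solution. We identify the eigenvalue by a deformation argument, as is done for periodic chains in \cite{DGHMT}.

\begin{lemma}\label{PF}
For $N\ge N_0$ we have $\langle B|\sT^M|B\rangle/\tau_N^M\to w_N$ as $M\to\infty$.
\end{lemma}
\begin{proof}
After conjugation by $\operatorname{diag}(1,-1)$ on the odd sites, all $e_k$ have nonnegative entries, and $\sT\ge I+y\sum e_k$ entrywise. By the Perron--Frobenius theorem $\sT$ has a simple, strictly dominant eigenvalue. Since $\tau_N$ is an eigenvalue that is continuous in $x$, the set of $x$ for which it is the dominant one is open and closed in $(0,x_0]$. It remains to see that this set is not empty.

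Let $x\to0$ with $N$ fixed. The only unbounded entry of $e_k$ is the diagonal entry $1/x$ at $\dn\up$. Each factor $1/x$ in an entry of $\sT$ thus requires a pair $\dn\up$ in the configuration between the two products defining $\sT$. There are at most $N$ such pairs, with equality only for $\dn\up\cdots\dn\up$. Hence $(x/y)^N\sT$ converges to a matrix with a single nonzero column, whose eigenvalues are $1,0,\dots,0$. By (\ref{tau}) we also have $(x/y)^N\tau_N\to1$.
\end{proof}

\section{The computation of $w_N$}\label{s5}

We return to a fixed $x$. Below, $c$ denotes a positive constant which may decrease from line to line, and $\approx$ means that the ratio is $1+O(e^{-cN})$. For periodic chains in this regime, Bethe ansatz determinants were turned into infinite products in \cite{IKMT}, and the second formula below is of that kind.

\begin{lemma}\label{l51}
We have
\[
V^2\approx\prod_j\omega_j|\vp(z_j)|,\qquad\det\cG\approx\prod_j\omega_j\prod_{n\ge1}(1+q^n).
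\]
\end{lemma}
\begin{proof}
Evaluating Lemma \ref{roots}(c) at $z_j$ gives $\omega_j|\vp(z_j)|\approx|1-z_j^2|\,|P'(z_j)|$. The product of the right sides is $V^2$. For the second formula, write
\[
\frac{\det\cG}{\prod\omega_j}=\det(\delta_{mn}+x^{m+n}s_{mn})_{m,n\ge1},\qquad s_{mn}=4\sum_j\frac{\sin mk_j\sin nk_j}{\omega_j}.
\]
By (\ref{quad}), $s_{mn}=\delta_{mn}+O(\eps^2r^{-m-n})$. Since $x<r$, the error matrix has trace norm $O(\eps^2)$.
\end{proof}

\begin{theorem}\label{t52}
With $f_c$ given by (\ref{fc}),
\[
\log w_N=N\Big(\la+2\sum_{m\ge1}\frac{q^{2m}(1-q^m)\ch2m\theta}{m(1+q^{2m})}\Big)-f_c+O(e^{-cN}).
\]
\end{theorem}
\begin{proof}
Take $\psi=\vp^{1/2}$ in (\ref{kn}). By (\ref{lim}) and Lemma \ref{roots}(b),
\begin{equation}\label{coef}
\hat\kappa_n=\frac{\hat a_n}{1+q^n}+\frac{x^nd_n}{(1-x^n)(1+q^n)},\qquad
\hat\nu_n=\frac{x^nd_n}{2(1-x^n)},
\end{equation}
up to errors $O(\eps^2(q/r')^n)$. In particular $\hat\nu_n$ is bounded independently of $N$. Since $x<r$ and $q<rr'$, the assumptions (\ref{hyp}) hold, with a multiple of $\eps$ in place of $\eps$. We insert Theorem \ref{t31} and Lemma \ref{l51} into (\ref{w}). The factors $\omega_j$ and $|\vp(z_j)|$ cancel, and we find
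\begin{equation}\label{w2}
w_N\approx\Big(\frac{(1-\beta_+^2)(1-\beta_-^2)}x\Big)^N\;\frac{e^{2\cE}\prod_j|a(z_j)|^2}{\prod_n(1+q^n)} .
\end{equation}

We have $\hat a_n=-N(\beta_+^n+\beta_-^n)/n$, and so
\[
\prod_j|a(z_j)|^2=\big(P(\beta_+)P(\beta_-)\big)^N\approx\exp\Big(-\sum_nn\hat a_n\hat P_n^\infty\Big).
\]
Replacing $\vp$ by $\vp^\infty$ in $\cE$ causes an error $O(N\eps^2)$. As $\hat\vp^\infty_n-\hat P^\infty_n=d_n$, the logarithm of the numerator in the last fraction of (\ref{w2}) is, up to $O(e^{-cN})$,
\[
\sum_{n\ge1}n\big(\hat a_nd_n-2(1-q^n)\hat\kappa_n\hat\nu_n\big)-4\sum_{m\ge1}(\hat\nu_{2m}+q^m\hat\kappa_{2m}),
\]
with the values (\ref{coef}). The terms with odd $n$ vanish. For $n=2m$ and $p=q^m$ we have $nd_n=-2$ and $n\hat\nu_n=-p/(1-p)$. The contribution of this $m$ is
\[
-2\hat a_{2m}-2p(1-p)\hat\kappa_{2m}+\frac{2p}{m(1-p)}
=-\frac{2(1+p)}{1+p^2}\,\hat a_{2m}+\frac{2p(1+p)}{m(1-p)(1+p^2)} .
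\]
Here $\hat a_{2m}=-Np\ch(2m\theta)/m$. Together with
\[
\log(1-\beta_+^2)(1-\beta_-^2)=-2\sum_m\frac{p\ch2m\theta}m,
\]
this gives the stated multiple of $N$. Finally $\sum_n\log(1+q^n)=\sum_mp/(m(1-p^2))$, and the constant term is
\[
\sum_{m\ge1}\frac1m\Big(\frac{2p(1+p)}{(1-p)(1+p^2)}-\frac p{1-p^2}\Big)
=\sum_{m\ge1}\frac{q^m+4q^{2m}+q^{3m}}{m(1-q^{4m})} .
\]
This is the logarithm of the product in (\ref{fc}).
\end{proof}

\section{The asymptotics for general rectangles}\label{s6}

By (\ref{ZT}) and Lemma \ref{PF}, for $N\ge N_0$ and $M\to\infty$,
\begin{equation}\label{strip}
Z_{M,N}\sim C_NL_N^M,\qquad L_N=\Big(\frac{\sqrt Q}y\Big)^N\tau_N,\qquad C_N=\Big(\frac y{1+y\sqrt Q}\Big)^Nw_N .
\end{equation}
To make this uniform in $N$ we use one probabilistic result. For $Q>4$ and $v_1v_2=Q$, in the free infinite-volume random-cluster measure, the probability that a given vertex is connected to distance $n$ is $O(e^{-cn})$. This is proved in \cite{DGHMT} for $v_1=v_2$ and in \cite{DLM} in general.

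\begin{lemma}\label{l61}
For $N\ge N_0$ we have $\log Z_{M,N}=M\log L_N+\log C_N+O(Ne^{-cM})$.
\end{lemma}
\begin{proof}
Give the $N$ edges between the first two rows the weight $e^K-1$, where $0\le K\le K_2=\log(1+v_2)$. Let $\mathbb P_{M,K}$ be the resulting random-cluster measure. At $K=0$ the partition function is $Z_{1,N}Z_{M-1,N}$. Differentiating in $K$ gives
\[
\log\frac{Z_{M,N}}{Z_{M-1,N}}=\log Z_{1,N}+\int_0^{K_2}\sum_{\{i,j\}}\Big(\frac1Q+\frac{Q-1}Q\,\mathbb P_{M,K}(i\leftrightarrow j)\Big)dK ,
\]
where the sum runs over these $N$ edges.

For $M'>M$, let $\mathcal C$ be the set of vertices connected to a row beyond the $M$th. Given $\mathcal C$, the rest of the configuration has the free measure on a subgraph of the first $M$ rows. By monotonicity in the edge weights,
\[
0\le\mathbb P_{M',K}(i\leftrightarrow j)-\mathbb P_{M,K}(i\leftrightarrow j)\le\mathbb P_{M',K}(\{i,j\}\cap\mathcal C\ne\emptyset)=O(e^{-cM}).
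\]
The last bound holds because $\mathbb P_{M',K}$ is dominated by the free infinite-volume measure. Letting $M'\to\infty$, we get $\log(Z_{M,N}/Z_{M-1,N})=\log L_N+O(Ne^{-cM})$. Now sum over the indices larger than $M$ and use (\ref{strip}).
\end{proof}

\begin{theorem}\label{main}
For every $Q>4$ and $0<\theta<\la$, the expansion (\ref{exp}) holds with the constants (\ref{fc}), (\ref{fb}) and (\ref{fs}). In particular, the corner free energy is given by the Vernier--Jacobsen product and does not depend on the anisotropy.
\end{theorem}
\begin{proof}
We may assume $N\ge N_0$, since otherwise both sides of (\ref{exp}) are $O(M)$. By (\ref{tau}) and Lemma \ref{roots}(b),
\[
\log\tau_N=2N\theta-2\sum_n\hat P^\infty_nx^n\sh n\theta+O(e^{-cN}).
\]
Inserting (\ref{lim}) gives $\log L_N=-Nf_b-f_s(\theta)+O(e^{-cN})$. Next,
\[
\log\frac y{1+y\sqrt Q}=\log\frac{\sh\theta}{\sh(\la+\theta)}=-\la-\sum_{m\ge1}\frac{(1-q^m)e^{-2m\theta}}m .
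\]
With Theorem \ref{t52} this yields $\log C_N=-Nf_s(\la-\theta)-f_c+O(e^{-cN})$. Lemma \ref{l61} completes the proof.
\end{proof}

The surface term was obtained twice, from the eigenvalue and from the overlap. The two results agree under $\theta\mapsto\la-\theta$, as a rotation of the rectangle demands.

\section*{Appendix A: The basic identity}

The $e_k$ satisfy the Temperley--Lieb relations with loop weight $\sqrt Q$. The number of loops associated with an edge set $A$ is $2k(A)+|A|-MN$. Building the rectangle row by row \cite[Ch.~12]{Bbook}, we obtain
\[
Z_{M,N}=Q^{MN/2}y^{-N(M-1)}\Big\langle B\Big|\sT^{M-1}\prod_{k=1}^{N-1}(1+ye_{2k})\Big|B\Big\rangle .
\]
Since $e_{2k-1}B=\sqrt Q\,B$, this is (\ref{ZT}).

Put $R_k(v)=\sh(v+\la)-\sh(v)\,e_k$. This operator multiplies $\up\up$ and $\dn\dn$ by $\sh(v+\la)$, and it multiplies $s$ by $\sh(\la-v)$. In the basis $\up\dn,\dn\up$ it has diagonal entries $e^{\pm v}\sh\la$ and off-diagonal entries $\sh v$. For $L$ sites with parameters $\xi_1,\dots,\xi_L$, and with $v=u-\la/2$, let
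\[
U(u)=R_L(v-\xi_L)\cdots R_1(v-\xi_1)\,R_1(v+\xi_1)\cdots R_L(v+\xi_L).
\]
Taking matrix elements in the auxiliary factor $L+1$, define
\[
\ob(u)=\frac{\langle\up|U|\dn\rangle}{\sh\la\sh2v},\qquad
\oc(u)=\frac{\langle\dn|U|\up\rangle}{\sh\la\sh2v},\qquad
\mathsf t(u)=x\langle\up|U|\up\rangle+x^{-1}\langle\dn|U|\dn\rangle .
\]
Up to a diagonal gauge, $U$ is Sklyanin's double-row monodromy matrix for the open XXZ chain, in the quantum group invariant limit of infinite boundary parameters. We quote the algebraic Bethe ansatz \cite{Sk} and the Gaudin formula for the norm \cite[Sect.~4]{KKM}, rewritten in the present normalization. Let $|0\rangle=\up\cdots\up$ and
\[
\alpha(u)=\prod_{k=1}^L\sh(u+\xi_k+\tfrac\la2)\sh(u-\xi_k+\tfrac\la2),\qquad
S(u,u')=\frac{\sh(u-u'-\la)\sh(u+u'-\la)}{\sh(u-u')\sh(u+u')},
\]
\[
\Phi_j=\log\Big(\frac{\alpha(u_j)}{\alpha(-u_j)}\prod_{l\ne j}\frac{S(u_j,u_l)}{S(-u_j,u_l)}\Big).
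\]

\begin{itemize}
\item[(i)] The operators $\ob(u)$ are even in $u$ and commute with each other. The same holds for $\oc(u)$.
\item[(ii)] Let $u_j=ik_j/2$ with $0<k_1<\dots<k_N<\pi$, and suppose that all $e^{\Phi_j}=1$. Then $\Omega=\prod\ob(u_j)|0\rangle$ and $\Omega'=\langle0|\prod\oc(u_j)$ satisfy the right and left eigenvalue equations for $\mathsf t(u)$, with eigenvalue
\[
\sum_\pm\frac{\sh(2u\pm\la)}{\sh2u}\,\alpha(\pm u)\prod_jS(\pm u,u_j).
\]
\item[(iii)] If moreover $\det(\partial\Phi_j/\partial u_l)\ne0$, then
\[
\langle\Omega'|\Omega\rangle=\prod_{j}\frac{-x\,\alpha(u_j)\alpha(-u_j)}{\sh\la\,\sh^22u_j}\,\prod_{j<l}S(u_j,u_l)S(-u_j,u_l)\,\det\Big(\frac{\partial\Phi_j}{\partial u_l}\Big).
\]
\end{itemize}
The formula in \cite{KKM} is stated for finite boundary parameters. It passes to our limit because a solution with nonzero Jacobian persists when these parameters are large.

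Now take $L=2N$ and $\xi_{2k}=-\xi_{2k-1}=t_k$. The next lemma is a limiting case of Kuperberg's formula for two U-turn boundaries \cite{Ku}, and the determinant in it is Tsuchiya's \cite{Ts}. We include the proof, by the Izergin--Korepin method, in order to fix the normalization. Let $p(u,t)=\prod_{\pm,\pm}\sh(u\pm t\pm\la/2)$ and
\[
\cZ_N=\frac{\prod_{j,k}p(u_j,t_k)\,\det\big(1/p(u_j,t_k)\big)}{\prod_{j<l}(\sh^2u_j-\sh^2u_l)(\sh^2t_j-\sh^2t_l)} .
\]

\medskip\noindent{\bf Lemma A.1.} {\it For arbitrary $u_j$ and $t_k$,}
\[
O_N:=\langle B|\ob(u_1)\cdots\ob(u_N)|0\rangle=(x^{1/2}\sh\la)^N\prod_k\sh(\la-2t_k)\cdot\cZ_N^2 .
\]
\begin{proof}
Write $t=t_N$. The function $O_N$ is a Laurent polynomial in $e^{2t}$ of degree at most $2N$. By the Yang--Baxter equation, $R_{L-1}(-2t)$ intertwines $U$ with the operator obtained by exchanging $\xi_{L-1}$ and $\xi_L$. Hence $\sh(\la+2t)O_N(t)=\sh(\la-2t)O_N(-t)$. So $O_N/\sh(\la-2t)$ is a polynomial in $\ch2t$ of degree at most $2N-1$, and so is $\cZ_N^2$. Both are even and symmetric in the $u_j$. It therefore suffices to compare them at $t=\la/2-u_N$, since the symmetries then supply $2N$ nodes.

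At this point $v_N+\xi_L=0$ and $R_L(0)=\sh\la$. Thus
\[
\ob(u_N)|0\rangle=\sh\la\sh(\la-2t)\prod_{k<N}\big(\sh(\la-t+t_k)\sh(\la-t-t_k)\big)^2\;\up\cdots\up\dn .
\]
Let $\ob^{(L)}$ denote the operator for $L$ sites. By conservation of spin, its matrix elements at site $L$ satisfy $\langle\up|\ob^{(L)}|\dn\rangle=0$ and
\begin{align*}
\langle\dn|\ob^{(L)}|\dn\rangle&=\sh(v+\xi_L+\la)\sh(v-\xi_L)\,\ob^{(L-1)},\\
\langle\up|\ob^{(L)}|\up\rangle&=\sh(v+\xi_L)\sh(v-\xi_L+\la)\,\ob^{(L-1)}.
\end{align*}
So site $L$ stays down under the remaining operators. The pairing with $s$ forces site $L-1$ to end up, with weight $x^{1/2}$, and hence that site is up throughout. We conclude that $O_N=x^{1/2}\sh\la\sh(\la-2t)\,W^2\,O_{N-1}$, where
\[
W=\prod_{k<N}\sh(\la-t+t_k)\sh(\la-t-t_k)\prod_{j<N}\sh(u_j+t+\tfrac\la2)\sh(u_j-t-\tfrac\la2).
\]
At the same point $p(u_N,t)=0$, and expanding the determinant gives $\cZ_N=\pm W\cZ_{N-1}$. The lemma follows by induction from $O_0=\cZ_0=1$.
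\end{proof}

\begin{proof}[Proof of Proposition \ref{basic}]
Put all $t_k=\theta/2$ and $z=e^{2u}$. Then $\alpha(u)=A(u)^2$, where $A(u)=(4x)^{-N}z^Na(1/z)$. Substitution shows that $e^{\Phi_j}=Y(z_j)$ identically in $u_1,\dots,u_N$. Since
\[
\log\frac{P(qz)}{P(q/z)}=-\sum_l\sum_{n\ge1}\frac{q^n}n(z^n-z^{-n})(z_l^n+z_l^{-n}),
\]
we get $(\partial\Phi_j/\partial u_l)=2\cG$.

At $u=(\la-\theta)/2$, half of the factors of $U$ equal $\sh\la$, and the others equal $R_k(-\theta)=\sh(\la-\theta)(1+ye_k)$. The weighted trace of $R_L(-\theta)$ over the auxiliary factor is $\sh(2\la-\theta)$. Therefore
\[
\mathsf t(u)=\sh^{2N}\!\la\;\sh^{2N-1}(\la-\theta)\,\sh(2\la-\theta)\;\sT .
\]
This is the light-cone construction of \cite{DV}. At this point $\alpha(-u)=0$ and $z=1/\beta_+$, so (ii) gives (\ref{tau}).

Transposing $U$ changes the signs of all $\xi_k$. Lemma A.1 thus yields
\begin{equation}\label{A1}
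\langle B|\Omega\rangle\langle\Omega'|B\rangle=\big(x\sh^2\!\la\,\sh(\la-\theta)\sh(\la+\theta)\big)^N\cZ_N^4 .
\end{equation}
To evaluate $\cZ_N$, keep the $t_k$ distinct for a moment. Let $W_\pm=\sh^2(u\pm\la/2)$, $A(\pm u)=\prod_l(W_\pm-\sh^2t_l)$ and $\ell_k(W)=\prod_{l\ne k}(W-\sh^2t_l)$. Partial fractions give
\[
\frac{\prod_lp(u,t_l)}{p(u,t_k)}=\frac{A(u)\ell_k(W_-)-A(-u)\ell_k(W_+)}{\sh\la\,\sh2u}.
\]
Replacing the $\ell_k$ by the monomials $W^m$, $0\le m<N$, cancels the Vandermonde determinant in the $\sh^2t_k$ up to sign. We may then set $t_k=\theta/2$. The function $W_+^m$ equals $(4x)^{-m}(z^m)^\flat$ plus a combination of such terms of lower degree, and $W_-(z)=W_+(1/z)$. Hence the real number $\cZ_N$ satisfies
\begin{equation}\label{A2}
|\cZ_N|=(2/\sh\la)^N(4x)^{-N^2}x^{-N(N-1)/2}\,|D|/V .
\end{equation}

In (iii) we have $-\sh^22u_j=|z_j-z_j^{-1}|^2/4$ and
\[
S(u_j,u_l)S(-u_j,u_l)=\frac{|1-qz_j/z_l|^2\,|1-qz_jz_l|^2}{q^2\,|z_j+z_j^{-1}-z_l-z_l^{-1}|^2}.
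\]
The product of the numerators over $j<l$ is
\[
\prod_j\frac{|P(qz_j)|}{(1-q)|1-qz_j^2|}=(1-q)^{-N}\prod_j\frac{|a(z_j)|^2}{|\vp(z_j)|}.
\]
It follows that
\begin{equation}\label{A3}
\langle\Omega'|\Omega\rangle=\Big(\frac{8x}{(1-q)\sh\la}\Big)^N(4x)^{-4N^2}q^{-N(N-1)}\,\frac{\det\cG}{V^2}\prod_j\frac{|a(z_j)|^6}{|\vp(z_j)|}\ne0 .
\end{equation}
Now combine (\ref{A1}), (\ref{A2}) and (\ref{A3}), using $1-q=2x\sh\la$ and
\[
4q\sh(\la-\theta)\sh(\la+\theta)=(1-\beta_+^2)(1-\beta_-^2).
\]
The result is (\ref{w}).
\end{proof}

As a check on the normalizations, take $N=1$. Then $\cos k_1=\ch\theta/\ch\la$, and formulas (\ref{tau}) and (\ref{w}) give $\tau_1=1+y\sqrt Q$ and $w_1=\sqrt Q=\langle B|B\rangle$, as they must.

\begin{thebibliography}{99}
\bibitem{BE0} E. L. Basor, T. Ehrhardt, Asymptotic formulas for determinants of a sum of finite Toeplitz and Hankel matrices, Math. Nachr. 228 (2001), 5--45.
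\bibitem{BE} E. L. Basor, T. Ehrhardt, Asymptotics of block Toeplitz determinants and the classical dimer model, Comm. Math. Phys. 274 (2007), 427--455.
\bibitem{B73} R. J. Baxter, Potts model at the critical temperature, J. Phys. C 6 (1973), L445--L448.
\bibitem{Bbook} R. J. Baxter, \emph{Exactly Solved Models in Statistical Mechanics}, Academic Press, 1982.
\bibitem{B16} R. J. Baxter, Surface and corner free energies of the self-dual Potts model, arXiv:1606.01616.
\bibitem{B17} R. J. Baxter, The bulk, surface and corner free energies of the square lattice Ising model, J. Phys. A 50 (2017), 014001.
\bibitem{FK} Baxter's formulas for planar critical FK-percolation with $q>4$ and the isotropic antiferroelectric 6-vertex model, preprint, arXiv:2612.13690.
\bibitem{DV} C. Destri, H. J. de Vega, Bethe ansatz and quantum groups: the light-cone lattice approach I, Nucl. Phys. B 374 (1992), 692--719.
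\bibitem{DGHMT} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021), 1363--1413.
\bibitem{DLM} H. Duminil-Copin, J.-H. Li, I. Manolescu, Universality for the random-cluster model on isoradial graphs, Electron. J. Probab. 23 (2018), no.~96.
\bibitem{E} T. Ehrhardt, A generalization of Pincus' formula and Toeplitz operator determinants, Arch. Math. 80 (2003), 302--309.
\bibitem{Hu} A. Hucht, The square lattice Ising model on the rectangle I: finite systems, J. Phys. A 50 (2017), 065201.
\bibitem{IKMT} A. G. Izergin, N. Kitanine, J. M. Maillet, V. Terras, Spontaneous magnetization of the XXZ Heisenberg spin-1/2 chain, Nucl. Phys. B 554 (1999), 679--696.
\bibitem{KKM} N. Kitanine, K. K. Kozlowski, J. M. Maillet, G. Niccoli, N. A. Slavnov, V. Terras, Correlation functions of the open XXZ chain I, J. Stat. Mech. (2007), P10009.
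\bibitem{KBP} A. Kl\"umper, M. T. Batchelor, P. A. Pearce, Central charges of the 6- and 19-vertex models with twisted boundary conditions, J. Phys. A 24 (1991), 3111--3133.
\bibitem{Ku} G. Kuperberg, Symmetry classes of alternating-sign matrices under one roof, Ann. of Math. 156 (2002), 835--866.
\bibitem{OB} A. L. Owczarek, R. J. Baxter, Surface free energy of the critical six-vertex model with free boundaries, J. Phys. A 22 (1989), 1141--1165.
\bibitem{Sk} E. K. Sklyanin, Boundary conditions for integrable quantum systems, J. Phys. A 21 (1988), 2375--2389.
\bibitem{Ts} O. Tsuchiya, Determinant formula for the six-vertex model with reflecting end, J. Math. Phys. 39 (1998), 5946--5951.
\bibitem{VJ} E. Vernier, J. L. Jacobsen, Corner free energies and boundary effects for Ising, Potts and fully packed loop models on the square and triangular lattices, J. Phys. A 45 (2012), 045003.
\end{thebibliography}
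\end{document}
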